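\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{booktabs}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\g{\mathfrak g}
\def\fa{\mathfrak a}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\Sym{{\rm Sym}}
\def\Ind{{\rm Ind}}
\def\As{{\rm As}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the holomorphy of the $L$-function of degree twenty for $\GL(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_4$ over an arbitrary number field, let $\chi$ be a unitary Hecke character, and let $\varrho$ be the $20$-dimensional representation of $\GL_4(\C)$ of highest weight $(2,1,0,0)$. We prove Langlands's holomorphy conjecture for the completed $L$-function $L(s,\pi,\varrho\otimes\chi)$: it is entire, except in one explicit degenerate situation, in which it has two simple poles on the boundary of the critical strip. Equivalently, $L(s,\pi\otimes\chi)$ always divides the Rankin--Selberg $L$-function $L(s,(\pi^\vee\otimes\chi)\times\wedge^2\pi)$. No local or global hypothesis on $\pi$ is needed. The proof converts a pole in the critical strip into a square-integrable automorphic form on the split group of type $E_8$.
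\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

\noindent Langlands attached an Euler product $L(s,\pi,r)$ to every cuspidal automorphic representation $\pi$ of $\GL_n$ and every finite-dimensional representation $r$ of $\GL_n(\C)$, cf.\ \cite{lan70}. His conjectures predict that it continues to the complex plane, satisfies a functional equation, and has no poles inside the critical strip. The last assertion is the automorphic counterpart of Artin's conjecture, and it meets the same obstacle. One can often write $L(s,\pi,r)$ as a quotient of two well understood $L$-functions, which gives the continuation and the functional equation. It then remains to show that {\it every} zero of the denominator is a zero of the numerator.

In this paper we do so for the representation $\varrho$ of $\GL_4(\C)$ defined by
$$\C^4\otimes\wedge^2\C^4\cong\varrho\oplus\wedge^3\C^4 .$$
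It is irreducible of dimension $20$. Let $F$ be a number field, let $\pi$ be a unitary cuspidal automorphic representation of $\GL_4(\A_F)$ with central character $\omega$, and let $\chi$ be a unitary Hecke character. In terms of Kim's exterior square lift $\wedge^2\pi$, the completed $L$-function in question is
$$L(s,\pi,\varrho\otimes\chi)=\frac{L(s,(\pi\otimes\chi)\times\wedge^2\pi)}{L(s,\pi^\vee\otimes\omega\chi)} .$$
It does not occur in the Langlands--Shahidi list, and we know of no integral representation for it. A priori, each of the infinitely many zeros of the denominator could be a pole.

Our main result, Thm.\ \ref{thm:main}, says that none of them is. More precisely, $L(s,\pi,\varrho\otimes\chi)$ is {\it entire}, unless $\pi^\vee\otimes\chi^{-1}\|\cdot\|^{-it}$ is an isobaric summand of $\wedge^2\pi$ for some $t\in\R$. In that case its only poles are simple ones at
$$s=it\qquad\text{and}\qquad s=1+it .$$
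The theorem includes the factors at all ramified and archimedean places, and $\pi$ is not assumed to be self-dual, cohomological or tempered anywhere.

For essentially self-dual $\pi$ the assertion follows from known cases of functoriality, see Prop.\ \ref{prop:selfdual}. For all other $\pi$ we use the split group of type $E_8$. It has a Levi subgroup of type $A_3\times A_3$, which carries the cuspidal representation $\pi\otimes\pi\otimes\chi$, and the attached Eisenstein series depends on two complex variables. The pole of $L(s,\pi\times\pi^\vee)$ at $s=1$ gives it a singular line, and we study the residue along this line. Its constant terms are indexed by chambers in a plane. Every term whose exponent violates Langlands's square-integrability criterion turns out to be divisible by the {\it denominator} above, while one of the other terms involves the {\it numerator} but not the denominator. At a pole of the quotient, the leading Taylor coefficient of the residue is therefore square-integrable, see Prop.\ \ref{prop:L2}. This forces $\pi$ to be essentially self-dual, which is the desired contradiction.

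Let us place this in the literature. Up to twists and duality, the non-trivial irreducible representations of $\GL_4(\C)$ of dimension less than $20$ are the standard representation, the exterior square, the symmetric square and the adjoint representation. The poles of their $L$-functions are treated in \cite{gj72}, in \cite{kim03}, in \cite{bg92, tak}, and in \cite{bg98, yang}, respectively. The prototype of a divisibility statement like ours is the theorem of Shimura and Gelbart--Jacquet, \cite{shi, gj78}, that the zeta function divides $L(s,\pi\times\pi^\vee)$ for $\pi$ on $\GL_2$. Its analogues in higher rank have been approached by integral representations, \cite{gin, hz}, and by trace formulas, \cite{jz, yang}.

Two earlier ideas are close to our argument. Excluding poles of $L$-functions by showing that a residual representation cannot exist is the method of Kim, \cite{kim99}, and Kim--Shahidi, \cite{ks99}, who work with maximal parabolic subgroups. Secondly, it is known that potential poles of residual Eisenstein series, caused by critical zeros in denominators, do not contribute to the spectrum in the unramified case supported on the Borel subgroup: see \cite{lan76}, App.\ III, and \cite{mw95}, App.\ III, for $G_2$, and \cite{dho, heg, ko} for general split groups. There the cancellation is verified from known properties of the $L$-functions. We argue in the opposite direction and deduce a property of $L$-functions from the spectral theory.

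\section{Preliminaries on $L$-functions and notation}

\subsection{Number fields and representations}
We fix a number field $F$ with ring of ad\`eles $\A=\A_F$ and id\`elic norm $\|\cdot\|$. Hecke characters and cuspidal automorphic representations are always unitary. Throughout, $\pi$ is a cuspidal automorphic representation of $\GL_4(\A)$ with central character $\omega$, and $\chi$ is a Hecke character. We call $\pi$ {\it essentially self-dual} if $\pi\cong\pi^\vee\otimes\eta$ for some Hecke character $\eta$. For a place $v$ of $F$, we write $\phi_v$ for the Langlands parameter of $\pi_v$, cf.\ \cite{ht, hen00}. All $L$-functions are {\it completed}, unless a superscript $S$ indicates that a finite set of places has been removed.

\subsection{Rankin--Selberg $L$-functions}\label{sect:RS}
Let $\tau$ and $\tau'$ be cuspidal automorphic representations of $\GL_n(\A)$ and $\GL_{n'}(\A)$. The local factors of $L(s,\tau\times\tau')$ are those of the tensor products of the local parameters. We shall use the following facts, for which we refer to \cite{js}, \cite{sha81}, the appendix of \cite{mw89}, and \cite{gs}.
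\begin{enumerate}
\item[(L1)] $L(s,\tau\times\tau')$ is entire, unless $\tau'\cong\tau^\vee\otimes\|\cdot\|^{-it}$ with $t\in\R$. In that case it has exactly two poles, at $s=it$ and $s=1+it$, and both are simple.
\item[(L2)] $L(s,\tau\times\tau')=\varepsilon(s,\tau\times\tau')L(1-s,\tau^\vee\times\tau'^\vee)$, with an exponential function $\varepsilon(s,\tau\times\tau')$.
\item[(L3)] All zeros of $L(s,\tau\times\tau')$ lie in the open strip $0<\re(s)<1$.
\item[(L4)] Once its poles are removed by a polynomial factor, $L(s,\tau\times\tau')$ is entire of finite order.
\end{enumerate}
The notation extends multiplicatively to isobaric sums of cuspidal representations.

\subsection{The $L$-function of degree twenty}
We recall the following result of Kim, \cite{kim03}, which was completed at the places above $2$ and $3$ by Henniart, \cite{hen09}.

\begin{thm}\label{thm:kim}
There is an isobaric sum $\wedge^2\pi$ of unitary cuspidal automorphic representations, of total degree $6$, whose local parameter at every place $v$ is $\wedge^2\phi_v$.
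\end{thm}

Let $\varrho$ be the irreducible representation of $\GL_4(\C)$ of highest weight $(2,1,0,0)$, and put
$$L(s,\pi,\varrho\otimes\chi):=\prod_v L(s,(\varrho\circ\phi_v)\otimes\chi_v).$$
Since $\C^4\otimes\wedge^2\C^4\cong\varrho\oplus((\C^4)^\vee\otimes\det)$, Thm.\ \ref{thm:kim} gives
\begin{equation}\label{eq:quot}
L(s,\pi,\varrho\otimes\chi)=\frac{L(s,(\pi\otimes\chi)\times\wedge^2\pi)}{L(s,\pi^\vee\otimes\omega\chi)} .
\end{equation}
Hence this function is meromorphic on $\C$, and by (L2) it satisfies
\begin{equation}\label{eq:FE}
L(s,\pi,\varrho\otimes\chi)=\varepsilon(s,\pi,\varrho\otimes\chi)\,L(1-s,\pi^\vee,\varrho\otimes\chi^{-1}),
\end{equation}
where the $\varepsilon$-factor is again an exponential function.

\subsection{Essentially self-dual representations}
We first dispose of the case which is covered by functoriality.

\begin{prop}\label{prop:selfdual}
If $\pi$ is essentially self-dual, then $L(s,\pi,\varrho\otimes\chi)$ is holomorphic for $0<\re(s)<1$.
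\end{prop}
\begin{proof}
Let $\pi\cong\pi^\vee\otimes\eta$. For a sufficiently large $S$, the product
$$L^S(s,\pi,\wedge^2\otimes\eta^{-1})\,L^S(s,\pi,\Sym^2\otimes\eta^{-1})=L^S(s,\pi\times\pi^\vee)$$
has a pole at $s=1$, and hence so does one of its two factors.

If the first factor has a pole, then $\eta$ is an isobaric summand of $\wedge^2\pi$. As $\wedge^2\pi\cong(\wedge^2\pi)^\vee\otimes\omega$, so is $\eta':=\omega\eta^{-1}$, say $\wedge^2\pi=\eta'\boxplus\Pi$. We have $\pi\otimes\eta'\cong\pi^\vee\otimes\omega$. Therefore \eqref{eq:quot} equals $L(s,(\pi\otimes\chi)\times\Pi)$, and (L1) applies.

If the second factor has a pole, then $\pi$ is a transfer from a quasi-split form of ${\rm GSpin}_4$, by \cite{hs, as}; see also \cite{ar}. This means that there are a quadratic \'etale $F$-algebra $K$ and a cuspidal automorphic representation $\pi_1$ of $\GL_2(\A_K)$ such that $\pi$ is the Asai transfer $\As(\pi_1)$. For $K=F\times F$, this is to be read as the tensor product transfer. Both transfers are compatible with local parameters at all places, \cite{ram00, ram02, kri03, kri12}. Let $c$ be the non-trivial automorphism of $K/F$, let $\eta_K$ be the attached character of order at most two, and let $\omega_1$ be the restriction of the central character $\omega_{\pi_1}$ to $\A^*$. For a local parameter $W$ of $\pi_1$ and $V=\As(W)$, one has
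$$\wedge^2V\cong\Ind_K^F(\Sym^2W\otimes\det W^c),\qquad \wedge^3V\cong V\otimes\omega_1\eta_K .$$
The restriction of $V$ to $K$ is $W\otimes W^c$. So the Clebsch--Gordan rule yields
$$V\otimes\wedge^2V\cong\Ind_K^F(\Sym^3W\otimes W^c\otimes\det W^c)\oplus(V\otimes\omega_1)\oplus(V\otimes\omega_1\eta_K),$$
and consequently
$$L(s,\pi,\varrho\otimes\chi)=L\big(s,\Sym^3\pi_1\times(\pi_1^c\otimes\omega_{\pi_1}^c\cdot(\chi\circ N_{K/F}))\big)\cdot L(s,\pi\otimes\omega_1\chi).$$
By \cite{ks02}, $\Sym^3\pi_1$ is an isobaric sum of unitary cuspidal representations with the expected parameter at every place. The claim follows from (L1), applied over $K$ and over $F$.
\end{proof}

\section{A Levi subgroup of $E_8$}

\subsection{The cuspidal datum}\label{sect:datum}
Let $G$ be the split group of type $E_8$ over $F$. Its dual group is $\widehat G=E_8(\C)$, with Lie algebra $\hat\g$. We start from the classical decomposition
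$$\hat\g=\mathfrak{sl}_9\oplus\wedge^3\C^9\oplus\wedge^6\C^9$$
and restrict it to $\GL(U)$, $U=\C^8$, embedded into $\SL_9(\C)$ by $g\mapsto{\rm diag}(g,\det(g)^{-1})$. This gives a grading $\hat\g=\bigoplus_{j=-3}^3\hat\g_j$, where a scalar $x\in\GL(U)$ acts on $\hat\g_j$ by $x^{3j}$, and
\begin{equation}\label{eq:grading}
\hat\g_0=\mathfrak{gl}(U),\qquad\hat\g_1=\wedge^3U,\qquad\hat\g_2=\wedge^6U,\qquad\hat\g_3=U\otimes\wedge^8U,\qquad\hat\g_{-j}=\hat\g_j^\vee .
\end{equation}
Write $U=V_1\oplus V_2$ with $V_1=V_2=\C^4$. The image $\widehat M$ of $\GL(V_1)\times\GL(V_2)$ in $\widehat G$ is a Levi subgroup of type $A_3\times A_3$. Letting in addition $c\in\C^*$ act on $\hat\g_j$ by $c^j$, we obtain a surjection
$$\iota:\GL_4(\C)\times\GL_4(\C)\times\C^*\longrightarrow\widehat M,$$
whose kernel is the torus $\{(x,x,x^{-3})\}$. By duality, the corresponding Levi subgroup of $G$ is
$$M\cong\{(g_1,g_2,t)\in\GL_4\times\GL_4\times\GL_1\ |\ \det(g_1)\det(g_2)=t^3\}.$$
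The group $\GL_4\times\GL_4\times\GL_1$ is the direct product of $M$ and the central subgroup $\{(y,1,y)\}$. Hence
$$\sigma:=(\pi\otimes\pi\otimes\chi)|_{M(\A)}$$
is an irreducible, unitary, generic cuspidal automorphic representation of $M(\A)$. Its Satake parameters are the images under $\iota$ of those of $\pi\otimes\pi\otimes\chi$.

\subsection{Roots}\label{sect:roots}
The real vector space $\check\fa_M=X^*(M)\otimes_\Z\R$ is a real form of the Lie algebra of the center of $\widehat M$. It has a basis $\varpi,\delta$, where $\varpi$ acts on $\hat\g_j$ by $j$, and $\delta\in\mathfrak{sl}(U)$ acts on $V_1$ by $\tfrac12$ and on $V_2$ by $-\tfrac12$. This basis is orthogonal for the Killing form, which we use to identify $\check\fa_M$ with its dual. We write elements of $\check\fa_{M,\C}$ as
$$\lambda=s\varpi+a\delta .$$
Let $\Sigma$ be the set of non-zero weights of $\check\fa_M$ on $\hat\g$, to which we refer as {\it roots}. The symbol $(j,d)$ denotes the linear form $\lambda\mapsto js+da$. For $\gamma\in\Sigma$, let $r_\gamma$ be the representation of $\widehat M$ on the root space of $\gamma$, so that $r_{-\gamma}=r_\gamma^\vee$. We shall be concerned with the line
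$$\lambda(z):=(z+\tfrac12)\varpi+\delta,\qquad z\in\C .$$
Table \ref{tab:roots} is obtained by inserting $U=V_1\oplus V_2$ into \eqref{eq:grading}. It lists one root out of each pair $\pm\gamma$. The third column shows the representation, or pair of representations, whose $L$-function is $L(\cdot,\sigma,r_\gamma)$. The last column shows the type of the Levi subgroup generated by $M$ and the multiples of $\gamma$. As a check, the dimensions in the second column add up to $108$, and $2\cdot108+\dim\widehat M=248$.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c c c c c}
\toprule
$\gamma$ & root space & $L$-function & $\gamma(\lambda(z))$ & type\\
\midrule
$\gamma_0=(0,1)$ & $V_1\otimes V_2^\vee$ & $\pi\times\pi^\vee$ & $1$ & $A_7$\\
$\gamma_+=(1,-\frac12)$ & $V_1\otimes\wedge^2V_2$ & $(\pi\otimes\chi)\times\wedge^2\pi$ & $z$ & $D_7$\\
$2\gamma_+=(2,-1)$ & $\wedge^2V_1\otimes\wedge^4V_2$ & $\wedge^2\pi\otimes\omega\chi^2$ & $2z$ & $D_7$\\
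$\gamma_-=(-1,\frac32)$ & $(\wedge^3V_2)^\vee$ & $\pi\otimes\omega^{-1}\chi^{-1}$ & $1-z$ & $A_4\times A_3$\\
\midrule
$(1,\frac12)$ & $\wedge^2V_1\otimes V_2$ & $(\pi\otimes\chi)\times\wedge^2\pi$ & $z+1$ & $D_7$\\
$(2,1)$ & $\wedge^4V_1\otimes\wedge^2V_2$ & $\wedge^2\pi\otimes\omega\chi^2$ & $2z+2$ & $D_7$\\
$(1,\frac32)$ & $\wedge^3V_1$ & $\pi^\vee\otimes\omega\chi$ & $z+2$ & $A_4\times A_3$\\
$(2,0)$ & $\wedge^3V_1\otimes\wedge^3V_2$ & $\pi^\vee\times(\pi^\vee\otimes\omega^2\chi^2)$ & $2z+1$ & $A_7$\\
$(3,-\frac12)$ & $V_2\otimes\wedge^8U$ & $\pi\otimes\omega^2\chi^3$ & $3z+1$ & $A_4\times A_3$\\
$(3,\frac12)$ & $V_1\otimes\wedge^8U$ & $\pi\otimes\omega^2\chi^3$ & $3z+2$ & $A_4\times A_3$\\
\bottomrule
\end{tabular}
\medskip
\caption{The roots which are positive on the chamber $C_+$.}
\label{tab:roots}
\end{table}

\subsection{Chambers}\label{sect:chambers}
The kernels of the roots are the eight lines
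$$a=0,\qquad s=0,\qquad s=\pm\tfrac16a,\qquad s=\pm\tfrac12a,\qquad s=\pm\tfrac32a .$$
They cut $\check\fa_M$ into sixteen open chambers $C$, which correspond to the parabolic subgroups $P_C$ of $G$ with Levi factor $M$. As both coordinate axes are walls, each chamber lies in one quadrant. We single out
$$C_+:=\{\tfrac12a<s<\tfrac32a\}\qquad\text{and}\qquad C_*:=\{s<\tfrac32a<0\},$$
and let $\Sigma(C)$ be the set of roots which are positive on $C_+$ and negative on $C$. Until the end of Sect.\ \ref{sect:L2form} we fix
\begin{equation}\label{eq:z0}
z_0\in\R,\quad\tfrac12\leq z_0<1,\qquad\text{and put}\qquad\lambda_0:=\lambda(z_0)\in C_+ .
\end{equation}

\begin{lem}\label{lem:chambers}
Let $C$ be a chamber.
\begin{enumerate}
\item If $a>0$ on $C$, then $\gamma_0\notin\Sigma(C)$.
\item If $a<0$ and $s>0$ on $C$, then $\Sigma(C)$ contains $\gamma_0$ and $\gamma_-$, but not $\gamma_+$.
\item If $a<0$ and $s<0$ on $C$, then $\langle\lambda_0,y\rangle<0$ for all non-zero $y$ in the closure of $C$.
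\item The set $\Sigma(C_*)$ contains $\gamma_0$ and $\gamma_+$, but not $\gamma_-$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\gamma_0(\lambda)=a$, $\gamma_+(\lambda)=s-\tfrac12a$ and $\gamma_-(\lambda)=\tfrac32a-s$. This gives (1), (2) and (4). Assertion (3) holds because $\varpi$ and $\delta$ are orthogonal and both coordinates of $\lambda_0$ are positive.
\end{proof}

The group $W(M):=N_{G(F)}(M)/M(F)$ permutes the roots and acts freely on the set of chambers.

\begin{lem}\label{lem:w}
If there is a $w\in W(M)$ with $w\sigma\cong\sigma$ and $w\lambda_0=-\lambda_0$, then $\pi$ is essentially self-dual.
\end{lem}
\begin{proof}
By Table \ref{tab:roots}, $\gamma=(3,\tfrac12)$ is the only root whose value at $\lambda_0$ is maximal. Hence $w\gamma=-\gamma$. As $w\sigma\cong\sigma$, the Satake parameters of $\sigma$ have the same eigenvalues in $r_\gamma$ and in $r_{-\gamma}=r_\gamma^\vee$. By strong multiplicity one, $\pi\otimes\omega^2\chi^3$ is self-dual.
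\end{proof}

\section{Eisenstein series}

\subsection{Intertwining operators}\label{sect:intops}
Put $P:=P_{C_+}$. As usual, we realize the normalized induced representations $\Ind_{P_C(\A)}^{G(\A)}[\sigma\otimes e^{\langle\lambda,H_M(\cdot)\rangle}]$ on spaces $I_C(\sigma)$ which do not depend on $\lambda$, and we only consider vectors which are finite under a fixed maximal compact subgroup in good position. Let
$$M(C,\lambda):I_{C_+}(\sigma)\longrightarrow I_C(\sigma)$$
be the standard global intertwining operator. Following \cite{sha90}, we write
\begin{equation}\label{eq:norm}
M(C,\lambda)=\prod_{\gamma\in\Sigma(C)}\frac{L(\gamma(\lambda),\sigma,r_\gamma)}{\varepsilon(\gamma(\lambda),\sigma,r_\gamma)\,L(1+\gamma(\lambda),\sigma,r_\gamma)}\cdot N(C,\lambda).
\end{equation}
Here $N(C,\lambda)=\otimes_vN_v(C,\lambda)$ is the product of the normalized local operators, almost all of which preserve the normalized spherical vectors. (In the convention of \cite{sha90}, our $r_\gamma$ appears as a contragredient.)

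The local $L$-factors in \eqref{eq:norm} are those defined by Shahidi. They agree at every place with the Rankin--Selberg factors indicated in Table \ref{tab:roots}. At archimedean places this is \cite{sha85}. At the other places it is \cite{sha84} for the rows of type $A$. For the rows of type $D_7$ it is the property by which Kim's lift is a local lift at every place: for $1\leq m\leq4$ and every generic representation $\tau_v$ of $\GL_m(F_v)$, Shahidi's factor for $\tau_v\otimes\pi_v$ and the representation $\C^m\otimes\wedge^2\C^4$, which is defined on ${\rm Spin}_{2m+6}$, equals $L(s,\tau_v\times(\wedge^2\pi)_v)$, cf.\ \cite{kim03}, Sect.\ 5. We use this for $m=4$ and $m=1$.

\begin{prop}\label{prop:N}
For every chamber $C$, the operator $N(C,\lambda)$ is holomorphic at $\lambda_0$, and $N(C,\lambda_0)\neq0$.
\end{prop}
\begin{proof}
It suffices to consider one place $v$. The operator $N_v(C,\lambda)$ is a composition of rank-one operators, one for each wall between $C_+$ and $C$. The argument of such an operator is $\gamma(\lambda)$, where $\gamma\in\Sigma(C)$ is the indivisible root defining the wall. By Table \ref{tab:roots}, two kinds occur, up to central tori and factors which play no role. The first kind is attached to $\GL_4\times\GL_4\subset\GL_8$ or to $\GL_4\times\GL_1\subset\GL_5$. For local components of cuspidal representations, it is holomorphic when its argument has non-negative real part, by \cite{mw89}, Prop.\ I.10. The second kind is attached to $A_3\times A_3\subset D_7$, which is the case $m=4$ above. For local components of cuspidal representations, it is holomorphic when its argument has real part at least $\tfrac12$, by \cite{kim03}, Sect.\ 3. At $\lambda_0$ all arguments are positive, and those of the second kind are $z_0$ and $z_0+1$. This proves holomorphy.

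Non-vanishing follows by an argument of Zhang, \cite{zha}, which we recall. Being generic and unitary, $\pi_v$ is a full standard module. So $\sigma_v$ is fully induced from $\tau_v\otimes e^{\langle\nu,H_{M'}(\cdot)\rangle}$, where $\tau_v$ is a generic tempered representation of a Levi subgroup $M'\subseteq M$ and $\nu$ is real. By induction in stages, $N_v(C,\lambda)$ is a normalized operator $N_{Q_2|Q_1}(\tau_v,\lambda+\nu)$ between two parabolic subgroups with Levi factor $M'$. The normalized operators for $\tau_v$ have the following properties, see \cite{art89}, \cite{sha90}, Sect.\ 7, and \cite{ho}. They are transitive for arbitrary triples of parabolic subgroups. The operator $N_{Q''|Q'}$ is holomorphic at each real point which is non-negative on the coroots that are positive for $Q'$ and negative for $Q''$. Finally, $N_{\overline Q|Q}$ is non-zero on the closed positive chamber of $Q$. Choose $Q$ such that $\lambda_0+\nu$ lies in this closed chamber. In the identity
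$$N_{\overline Q|Q}=N_{\overline Q|Q_2}\circ N_{Q_2|Q_1}\circ N_{Q_1|Q}$$
the two outer factors only involve coroots which are positive for $Q$. Hence all three factors are holomorphic at $\lambda_0+\nu$. As the left hand side does not vanish there, neither does the middle factor.
\end{proof}

\begin{cor}\label{cor:M}
In a neighbourhood of $\lambda_0$ we have
$$M(C,\lambda)=\prod_{\gamma\in\Sigma(C)\cap\{\gamma_0,\gamma_+,\gamma_-\}}u_\gamma(\lambda)\cdot N'(C,\lambda),$$
where $N'(C,\lambda)$ is holomorphic, $N'(C,\lambda_0)\neq0$, and
\begin{align*}
u_{\gamma_0}(\lambda)&:=L(a,\pi\times\pi^\vee),\\
u_{\gamma_+}(\lambda)&:=L(\gamma_+(\lambda),(\pi\otimes\chi)\times\wedge^2\pi)\cdot L(2\gamma_+(\lambda),\wedge^2\pi\otimes\omega\chi^2),\\
u_{\gamma_-}(\lambda)&:=L(\gamma_-(\lambda),\pi\otimes\omega^{-1}\chi^{-1}).
\end{align*}
In particular, if $D(\lambda):=(a-1)(\gamma_+(\lambda)-z_0)$, then $D(\lambda)M(C,\lambda)$ is holomorphic at $\lambda_0$ for all $C$.
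\end{cor}
\begin{proof}
By Table \ref{tab:roots}, all other $L$-functions in \eqref{eq:norm}, including all denominators, have an argument greater than $1$ at $\lambda_0$. They are holomorphic and non-zero there by (L1) and (L3). So the first claim follows from Prop.\ \ref{prop:N}. By (L1), near $\lambda_0$ the function $u_{\gamma_0}$ has a simple pole along $a=1$, the function $u_{\gamma_-}$ is holomorphic, and so is the first factor of $u_{\gamma_+}$. The second factor of $u_{\gamma_+}$ can only have a pole if $z_0=\tfrac12$, along $\gamma_+(\lambda)=z_0$. Its order is the multiplicity of the character $\eta=\omega^{-1}\chi^{-2}$ in $\wedge^2\pi$. This is at most one, because $L^S(s,\pi\times(\pi\otimes\eta^{-1}))$ has at most a simple pole at $s=1$, while $L^S(s,\pi,\Sym^2\otimes\eta^{-1})$ does not vanish there, \cite{sha97}.
\end{proof}

\subsection{Constant terms}\label{sect:ct}
For $f\in I_{C_+}(\sigma)$, let $E(f,\lambda)$ be the Eisenstein series on $G(\A)$ attached to $P$. We fix a Borel subgroup contained in $P$. If $Q$ is a standard parabolic subgroup associate to $P$, then the constant term along $Q$ is
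\begin{equation}\label{eq:ct}
E(f,\lambda)_Q=\sum_{w\in W(\check\fa_M,\check\fa_Q)}e^{\langle w\lambda+\rho_Q,H_Q(\cdot)\rangle}\,M(w,\lambda)f,
\end{equation}
cf.\ \cite{mw95}, II.1.7. The pairs $(Q,w)$ correspond bijectively to the chambers $C$ by $P_C=w^{-1}Qw$, and $M(w,\lambda)$ is $M(C,\lambda)$ followed by the isomorphism given by translation by $w$. Since $\lambda_0$ lies in an open chamber, the points $w\lambda_0$ occurring for a fixed $Q$ are pairwise distinct. We need three standard facts from \cite{mw95}, I.3.4, I.4.10, I.4.11 and IV.1.9.
\begin{enumerate}
\item[(E1)] If a polynomial multiple of all the constant terms \eqref{eq:ct} is holomorphic at a point, then so is the same multiple of $E(f,\lambda)$. Thus $D(\lambda)E(f,\lambda)$ is holomorphic at $\lambda_0$, by Cor.\ \ref{cor:M}.
\item[(E2)] The Taylor coefficients of $D(\lambda)E(f,\lambda)$ at $\lambda_0$ are automorphic forms, concentrated on the associate class of $P$. Their constant terms are the Taylor coefficients of the constant terms.
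\item[(E3)] (Langlands's criterion.) Such a Taylor coefficient is square-integrable if, for every chamber $C$ which contributes to one of its constant terms, $\langle\lambda_0,y\rangle<0$ holds for all non-zero $y$ in the closure of $C$.
\end{enumerate}

\subsection{Square-integrable Taylor coefficients}
The following symmetry of the residual spectrum goes back to Langlands, \cite{lan76}. For maximal parabolic subgroups it is the observation exploited in \cite{kim99}. We include a proof.

\begin{lem}\label{lem:herm}
If some Taylor coefficient $\Phi$ of $D(\lambda)E(f,\lambda)$ at $\lambda_0$ is non-zero and square-integrable, then there is a $w\in W(M)$ with $w\sigma\cong\sigma$ and $w\lambda_0=-\lambda_0$.
\end{lem}
\begin{proof}
Write $\sigma=\sigma_0\otimes e^{\langle i\xi,H_M(\cdot)\rangle}$ with $\xi\in\check\fa_M$, where $\sigma_0$ is trivial on the connected real split component of the center. In this proof we regard $E$ as an Eisenstein series for $\sigma_0$ in the variable $\mu=\lambda+i\xi$, and we put $\mu_0:=\lambda_0+i\xi$. Let $\Lambda^T$ be Arthur's truncation operator. For sufficiently regular $T$, Langlands's inner product formula, \cite{art80}, Sect.\ 4, reads
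$$\big(\Lambda^TE(f,\mu),\Lambda^TE(f,\mu')\big)=\sum_Q\ \sum_{w_1,w_2\in W(\check\fa_M,\check\fa_Q)}\frac{e^{\langle w_1\mu+w_2\overline{\mu'},T\rangle}}{\theta_Q(w_1\mu+w_2\overline{\mu'})}\,\big(M(w_1,\mu)f,M(w_2,\mu')f\big),$$
where $\theta_Q$ is a product of linear forms. Only pairs with $w_1\sigma_0\cong w_2\sigma_0$ contribute.

Multiply this identity by the polynomial $D$ in the first variable and by its conjugate in the second. The left hand side becomes holomorphic in $(\mu,\overline{\mu'})$ at $(\mu_0,\overline{\mu_0})$, and $\|\Lambda^T\Phi\|^2$ is one of its Taylor coefficients. Multiplication by the product $\Theta$ of all denominators is injective on power series. So this coefficient is a finite linear combination, independent of $T$, of Taylor coefficients of $\Theta$ times the right hand side, and those may be computed term by term. It follows that
$$\|\Lambda^T\Phi\|^2=\sum_{Q,\ w_1\sigma_0\cong w_2\sigma_0}p_{w_1,w_2}(T)\,e^{\langle w_1\mu_0+w_2\overline{\mu_0},T\rangle}$$
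with polynomials $p_{w_1,w_2}$.

Let $T$ tend to infinity along a ray in the positive chamber on which none of the non-zero exponents in this sum vanishes. The operator $\Lambda^T$ is an orthogonal projection, and $\Lambda^T\Phi$ agrees with $\Phi$ on any given compact set once $T$ is large. Hence the left hand side tends to $\|\Phi\|^2$, which is finite and non-zero. An exponential polynomial in one real variable without the exponent $0$ cannot have such a limit. Thus $w_1\mu_0+w_2\overline{\mu_0}=0$ for some pair with $w_1\sigma_0\cong w_2\sigma_0$. Then $w:=w_2^{-1}w_1$ satisfies $w\lambda_0=-\lambda_0$, $w\xi=\xi$ and $w\sigma_0\cong\sigma_0$, as required.
\end{proof}

\section{Holomorphy}

\subsection{From a pole to a square-integrable form}\label{sect:L2form}
The following is the central step of the paper.

\begin{prop}\label{prop:L2}
Assume that $L(s,\pi,\varrho\otimes\chi)$ has a pole at the point $s=z_0$ of \eqref{eq:z0}. Then, for a suitable $f\in I_{C_+}(\sigma)$, some Taylor coefficient of $D(\lambda)E(f,\lambda)$ at $\lambda_0$ is non-zero and square-integrable.
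\end{prop}
\begin{proof}
Put
$$m_+:=\ord_{z=z_0}L(z,(\pi\otimes\chi)\times\wedge^2\pi),\qquad m_-:=\ord_{z=z_0}L(z,\pi^\vee\otimes\omega\chi).$$
By \eqref{eq:quot}, our assumption means that $m_+<m_-$. By (L2), $m_-$ is also the order at $z_0$ of
$$u_{\gamma_-}(\lambda(z))=L(1-z,\pi\otimes\omega^{-1}\chi^{-1}).$$
Using Cor.\ \ref{cor:M}, choose $f$ such that $N'(C_*,\lambda_0)f\neq0$. We restrict to the line $a=1$ and set
$$R(z):=\big(D(\lambda)E(f,\lambda)\big)\big|_{\lambda=\lambda(z)},\qquad R_C(z):=\big(D(\lambda)M(C,\lambda)f\big)\big|_{\lambda=\lambda(z)} .$$
These functions are holomorphic at $z_0$. On this line, $\gamma_+(\lambda)-z_0$ restricts to $z-z_0$, and $(a-1)u_{\gamma_0}(\lambda)$ restricts to the non-zero residue of $L(a,\pi\times\pi^\vee)$ at $a=1$. We now combine Cor.\ \ref{cor:M} with Lem.\ \ref{lem:chambers}.

If $a>0$ on $C$, then $u_{\gamma_0}$ does not occur in $M(C,\lambda)$. So the factor $a-1$ of $D(\lambda)$ is not cancelled, and
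\begin{equation}\label{eq:upper}
R_C=0 .
\end{equation}
If $a<0$ and $s>0$ on $C$, then $u_{\gamma_0}$ and $u_{\gamma_-}$ occur, but $u_{\gamma_+}$ does not. Hence
\begin{equation}\label{eq:fourth}
\ord_{z=z_0}R_C\geq m_-+1 .
\end{equation}
For $C=C_*$, the factors $u_{\gamma_0}$ and $u_{\gamma_+}$ occur, but $u_{\gamma_-}$ does not. Since $2z_0\geq1$, the function $L(2z,\wedge^2\pi\otimes\omega\chi^2)$ has no zero at $z_0$, by (L3). Our choice of $f$ therefore gives
\begin{equation}\label{eq:star}
\ord_{z=z_0}R_{C_*}\leq m_++1 .
\end{equation}

Let $m$ be the minimum of the orders of all the $R_C$ at $z_0$, and let $\Phi$ be the coefficient of $(z-z_0)^m$ in $R(z)$. We compute the constant terms of $\Phi$ from \eqref{eq:ct} and (E2). As no $R_C$ has order less than $m$, derivatives of the exponential factors do not appear. So the contribution of a chamber $C$ is the translate of the $m$-th Taylor coefficient of $R_C$, multiplied by $e^{\langle w\lambda_0+\rho_Q,H_Q(\cdot)\rangle}$. At least one contribution is non-zero, and different contributions to the same constant term have different exponents. Hence $\Phi\neq0$.

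By \eqref{eq:star} we have $m\leq m_++1<m_-+1$. In view of \eqref{eq:upper} and \eqref{eq:fourth}, only chambers on which $a<0$ and $s<0$ contribute to the constant terms of $\Phi$. By Lem.\ \ref{lem:chambers}.(3) and (E3), $\Phi$ is square-integrable.
\end{proof}

\subsection{The main result}
We can now determine all poles of the $L$-function of degree twenty.

\begin{thm}\label{thm:main}
Let $F$ be a number field, let $\pi$ be a unitary cuspidal automorphic representation of $\GL_4(\A_F)$, and let $\chi$ be a unitary Hecke character of $F$. Let $\varrho$ be the irreducible representation of $\GL_4(\C)$ of highest weight $(2,1,0,0)$.
\begin{enumerate}
\item If $\pi^\vee\otimes\chi^{-1}\|\cdot\|^{-it}$ is an isobaric summand of $\wedge^2\pi$ for some $t\in\R$, then the completed $L$-function $L(s,\pi,\varrho\otimes\chi)$ has simple poles at $s=it$ and $s=1+it$, and no other poles.
\item In all other cases, and in particular if $\wedge^2\pi$ is cuspidal, $L(s,\pi,\varrho\otimes\chi)$ is entire.
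\end{enumerate}
Moreover, $L(s,\pi,\varrho\otimes\chi)$ satisfies \eqref{eq:FE} and is bounded in vertical strips away from its poles.
\end{thm}
\begin{proof}
We first show that there is no pole in the strip $0<\re(s)<1$. By Prop.\ \ref{prop:selfdual}, we may assume that $\pi$ is not essentially self-dual. Suppose that $z_0$ is a pole in the strip. Passing to $(\pi^\vee,\chi^{-1})$ if necessary, we may assume by \eqref{eq:FE} that $\re(z_0)\geq\tfrac12$. Replacing $\chi$ by $\chi\|\cdot\|^{i\,{\rm Im}(z_0)}$, we may also assume that $z_0$ is real. Then $z_0$ is as in \eqref{eq:z0}. By Prop.\ \ref{prop:L2} and Lem.\ \ref{lem:herm}, there is a $w\in W(M)$ with $w\sigma\cong\sigma$ and $w\lambda_0=-\lambda_0$. By Lem.\ \ref{lem:w}, $\pi$ is essentially self-dual. This is a contradiction.

Outside the strip, the denominator of \eqref{eq:quot} is holomorphic and non-zero, by (L1) and (L3). So the poles of $L(s,\pi,\varrho\otimes\chi)$ are exactly those of $L(s,(\pi\otimes\chi)\times\wedge^2\pi)$. Since $\wedge^2\pi$ has at most one cuspidal summand of degree $4$, (L1) gives (1) and (2).

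Finally, remove the poles by a polynomial factor. By (L4), the resulting entire function is a quotient of two entire functions of finite order, so it has finite order. It is bounded on the line $\re(s)=2$, by the Euler product and Stirling's formula, and hence on the line $\re(s)=-1$, by \eqref{eq:FE}. The same holds for any pair of lines further out. The Phragm\'en--Lindel\"of principle now gives the last assertion.
\end{proof}

\begin{cor}\label{cor:div}
For all $\pi$ and $\chi$ as in Thm.\ \ref{thm:main}, every zero of $L(s,\pi\otimes\chi)$ is a zero of $L(s,(\pi^\vee\otimes\chi)\times\wedge^2\pi)$ of at least the same multiplicity.
\end{cor}
\begin{proof}
Apply Thm.\ \ref{thm:main} and \eqref{eq:quot} to the pair $(\pi^\vee,\omega\chi)$, and use $\wedge^2(\pi^\vee)\otimes\omega\cong\wedge^2\pi$ together with (L3).
\end{proof}

\begin{rem}[The other representations of dimension twenty]
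Up to twists and duality, $\GL_4(\C)$ has two further irreducible representations of dimension $20$, of highest weights $(2,2,0,0)$ and $(3,0,0,0)$. Neither occurs in the root spaces of Table \ref{tab:roots}, and we make no claim about their $L$-functions.
\end{rem}

\subsection{An example: Maass forms for $\SL_4(\Z)$}
Let $F=\Q$, and let $\pi$ be generated by a Hecke--Maass cusp form for $\SL_4(\Z)$ which is not self-dual. If $\alpha_1,\dots,\alpha_4$ are its Satake parameters at a prime $p$, then the local factor of $L(s,\pi,\varrho)$ at $p$ is
$$\prod_{i\neq j}\big(1-\alpha_i^2\alpha_j\,p^{-s}\big)^{-1}\prod_{i<j<k}\big(1-\alpha_i\alpha_j\alpha_k\,p^{-s}\big)^{-2}.$$
A character $\eta$ with $\pi\cong\pi\otimes\eta$ or $\pi\cong\pi^\vee\otimes\eta$ is unramified at all primes and satisfies $\eta^4=1$, so it is trivial. Thus $\pi$ is not essentially self-dual and has no non-trivial self-twist. By the criterion of Asgari--Raghuram, \cite{ar}, these two properties imply that $\wedge^2\pi$ is cuspidal. Thm.\ \ref{thm:main} therefore shows that $L(s,\pi,\varrho\otimes\chi)$ is entire for every primitive Dirichlet character $\chi$, the trivial one included.

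\end{document}
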